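\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks[4]

\title[Optimal Hessian Estimates for the Sigma-2 Equation]{Optimal Hessian Estimates for the Sigma-2 Equation with Dini Right-Hand Side in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$, and let $f$ lie between two positive constants and have modulus of continuity $\omega$. We prove that admissible solutions of $\sigma_2(D^2u)=f(x,u,Du)$ in $B_1\subset\R^n$ satisfy
$|D^2u|\le\exp\big(C(1+\osc u+\int_0^1\omega(r)\,dr/r)\big)$ in $B_{1/2}$.
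Examples show that the linear dependence of the exponent on $\osc u$ and on the Dini integral is optimal in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The sigma-2 equation
\begin{equation}\label{eq}
\sigma_2(D^2u)=\sum_{i<j}\lambda_i\lambda_j=f(x,u,Du)>0,
\end{equation}
where $\lambda_i$ are the eigenvalues of $D^2u$, is the first nonlinear member of the family of $\sigma_k$-Hessian equations. It is elliptic on the branch $\Delta u>0$, and solutions on this branch are called \emph{admissible}.

For $k\ge3$ the examples of Pogorelov and Urbas \cite{Ur} rule out interior Hessian estimates. For $\sigma_2(D^2u)=1$ such estimates were proved by Heinz \cite{Hz} for $n=2$, by Warren--Yuan \cite{WY3} for $n=3$, by Shankar--Yuan \cite{SY} for $n=4$, and recently by Li--Wu \cite{LW} for all $n$. In the plane the size of the bound is also understood: it is $C\exp(C\|Du\|_\infty)$, and this is sharp \cite{WY2}. For $n=3$ the bound of \cite{WY3} is $C\exp(C\|Du\|_\infty^3)$, and Wang--Yuan \cite{WaY} lowered the power to $2$. The bound of \cite{SY} comes from compactness. It is natural to ask:

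\begin{problem}
For $n\ge3$, what is the optimal growth of the interior Hessian bound for \eqref{eq}, in terms of the size of $u$ and the continuity of $f$?
\end{problem}

We answer this question in all dimensions.

\begin{theorem}\label{main}
Let $n\ge2$. Let $f:B_1\times\R\times\R^n\to[\Lambda^{-1},\Lambda]$ satisfy $|f(X)-f(X')|\le\omega(|X-X'|)$ with $\omega$ nondecreasing. If $u$ is a smooth admissible solution of \eqref{eq} in $B_1\subset\R^n$, then
\begin{equation}\label{est}
\sup_{B_{1/2}}|D^2u|\le\exp\left(C\Big(1+\osc_{B_1}u+\int_0^1\frac{\omega(r)}{r}\,dr\Big)\right),
\end{equation}
where $C$ depends only on $n$ and $\Lambda$.
\end{theorem}

In particular, by scaling, solutions of $\sigma_2(D^2u)=1$ in $B_R$ satisfy
\[
|D^2u(0)|\le C(n)\exp\big(C(n)\|Du\|_{L^\infty(B_R)}/R\big).
\]
Neither $\osc u$ nor the Dini integral in \eqref{est} can be replaced by a sublinear function of itself.

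\begin{theorem}\label{sharp}
Let $n\ge2$. There are absolute constants $c,C>0$ with the following properties.

\emph{(i)} For every $M\ge4$ there is a smooth admissible solution of $\sigma_2(D^2u)=1$ in $B_1$ with $\osc u\le M$ and $|D^2u(0)|\ge e^{M-4}$.

\emph{(ii)} Let $\omega:[0,\infty)\to[0,1]$ be concave with $\omega(0)=0$, and let $0\le\mathcal D<\int_0^1\omega(r)\,dr/r\le\infty$. There is a smooth admissible $u$ in $B_1$ such that $f=\sigma_2(D^2u)$ takes values in $[1/2,2]$ and has modulus of continuity $\omega$, while $\osc u\le C$ and $|D^2u(0)|\ge e^{c\mathcal D}$.
\end{theorem}

Thus no Hessian estimate holds for any concave modulus that fails the Dini condition. The estimate passes to weak solutions in the usual way.

\begin{corollary}\label{visc}
Let $f=f(x)$ be as in Theorem \ref{main}, with finite Dini integral. Every bounded continuous admissible viscosity solution of \eqref{eq} in $B_1$ belongs to $C^{1,1}_{\rm loc}(B_1)$ and satisfies \eqref{est} almost everywhere.
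\end{corollary}

We recall what is known for variable right-hand sides. For $f(x,u,Du)\in C^{1,1}$, Hessian estimates are due to Qiu \cite{Qiu} for $n=3$ and to Fan \cite{Fan} for $n=4$. Fan's bound is implicit, and for $n\ge5$ it requires a dynamic semi-convexity condition. Li--Wu \cite{LW} indicate how their method covers such $f$ in every dimension. Chen--Zhou--Zhu \cite{CZZ} treated H\"older continuous $f(x)$. Hung--Liu--Trudinger \cite{HLT} used a three-point maximum principle to treat right-hand sides $f(x,u,Du)$ that are Dini continuous in $x$. Lyu \cite{Ly1,Ly2} proved $W^{2,p}$ estimates for continuous $f$ and $W^{2,1+\varepsilon}$ estimates for bounded $f$. For bounded $f$, $C^{1,\alpha}$ estimates were obtained by Lyu \cite{Ly2} and He \cite{He}.

The existence of \emph{some} bound under the hypotheses of Theorem \ref{main} can be deduced by combining \cite{HLT} with these $C^{1,\alpha}$ estimates. Our contribution is the optimal bound. To our knowledge it is new for every $n\ge3$, even when $f\equiv1$.

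The proof starts from an idea of Li--Wu \cite{LW}. Let $W$ solve $\sigma_2(D^2W)=1/4$ with the boundary values of $u$. Then $W-u$ can serve as the cutoff in the Pogorelov estimate of Chou--Wang \cite{CW}, provided it is bounded from below. Write $M=2+\osc u$. To reach \eqref{est} we need three things.

First, we need $W-u\ge e^{-CM}$. The barrier in \cite{LW} has higher powers of $M$ in its exponent, so we use an integral method instead. From Serre's inequality for divergence-free tensors \cite{Se} we derive a Sobolev inequality adapted to the linearized operator. It yields a weak Harnack inequality with constant $e^{CM}$ (Proposition \ref{harnack}), which is the main new tool. The logarithmic estimate in its proof follows Moser \cite{Mo} and Bombieri--De Giorgi--Miranda \cite{BDM}.

Second, every later step may lose only a fixed power of $e^M$. We use the comparison equation of Chen--Zhou--Zhu \cite{CZZ}, whose right-hand side becomes smooth where the trace is large, together with their integral comparison estimate and Lyu's weighted form of the argument \cite{Ly1,Ly2}. Sections \ref{S3} and \ref{S4} are quantitative versions of these arguments. We give full proofs because the dependence of the constants is essential here.

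Third, we must pass from $W^{2,p}$ to $W^{2,\infty}$ without the Evans--Krylov estimate, whose constants depend too badly on the ellipticity ratio. We do this by an iteration on the levels of $\Delta u$. Each step raises the level by a factor $e^{C\varepsilon}$, where $\varepsilon$ is essentially the oscillation of $f$ at the current scale and $C$ does not depend on the ellipticity ratio. This produces the Dini integral in \eqref{est}.

Section \ref{S2} contains the weak Harnack inequality and Section \ref{S3} the comparison equation. Section \ref{S4} gives the $C^{1,\gamma}$ and $W^{2,p}$ estimates, and Section \ref{S5} the iteration. The main theorems are proved in Section \ref{S6}.

A constant is \emph{universal} if it depends only on $n$ and $\Lambda$. The letters $c,C$ denote positive universal constants that may change from line to line. When $N\ge2$, universal factors are absorbed into $N^C$.

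\section{Weak Harnack Inequality}\label{S2}

Let $\Gamma_2$ be the set of symmetric matrices $A$ with $\tr A>0$ and $\sigma_2(A)>0$, and put $F(A)=(\tr A)I-A$. A function $v$ is admissible if $D^2v\in\Gamma_2$. For such $v$ we write
\[
F=F(D^2v),\qquad L_v=F_{ij}\partial_{ij},\qquad |\nabla_F\varphi|^2=F_{ij}\varphi_i\varphi_j.
\]
The rows of $F$ are divergence free. Since $\sigma_2$ is quadratic,
\begin{equation}\label{quad}
\begin{gathered}
\sigma_2(A+X)=\sigma_2(A)+\tr(F(A)X)+\sigma_2(X),\\
\sigma_2(D^2u)-\sigma_2(D^2w)=L_{(u+w)/2}(u-w).
\end{gathered}
\end{equation}

\subsection{Preliminaries}

\begin{lemma}\label{alg}
Let $A\in\Gamma_2$ be diagonal with entries $\lambda_1\ge\dots\ge\lambda_n$, and let $s=\tr A$, $F=F(A)$.

\emph{(i)} $|A|<s$, $F\le2sI$, $F_{ii}\ge s/4$ for $i\ge2$, and
$F\ge\frac1{2s}\big(2\sigma_2(A)+\sum_{i\ge2}\lambda_i^2\big)I$.

\emph{(ii)} If $\tr B>0$, then $\tr(FB)\ge\frac{\tr B}{\tr A}\sigma_2(A)+\frac{\tr A}{\tr B}\sigma_2(B)$.

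\emph{(iii)} $4\sigma_2(A)\sigma_2(X)\le(\tr(FX))^2$ for every symmetric $X$.
\end{lemma}

\begin{proof}
We have $s^2=|A|^2+2\sigma_2(A)$. Hence $\lambda_i\le s/\sqrt2$ for $i\ge2$, and $(s-\lambda_1)(s+\lambda_1)=2\sigma_2(A)+\sum_{i\ge2}\lambda_i^2$. This gives (i). Part (ii) follows from $2\tr(AB)\le\frac{\tr B}{\tr A}|A|^2+\frac{\tr A}{\tr B}|B|^2$. For (iii) we may assume $\sigma_2(X)>0$, so that $\tr X\ne0$. The quadratic polynomial $t\mapsto\sigma_2(A+tX)$ is nonpositive where $\tr(A+tX)=0$, so its discriminant is nonnegative.
\end{proof}

By (ii) and \eqref{quad}, $\Gamma_2$ is convex and $\sigma_2^{1/2}$ is concave on it. The second identity in \eqref{quad} then gives the comparison principle.

The next lemma extends the gradient estimate of \cite{Tr,CW} to bounded right-hand sides; see also \cite{He}. We prove it by the method of Ishii--Lions \cite{IL}.

\begin{lemma}\label{grad}
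If $v\in C^2(B_r)$ is admissible and $\sigma_2(D^2v)\le\Lambda$, then
$|Dv(0)|\le C(n)\big(r^{-1}\osc v+r\sqrt\Lambda\big)$.
\end{lemma}

\begin{proof}
By scaling we may assume $r=1$, $\osc v\le1$ and $\sigma_2(D^2v)\le1$. Let $\phi(t)=t-\frac12t^{5/4}$. It suffices to show that, for $K=K(n)$ large,
\[
v(x)-v(y)-K\phi(|x-y|)-16|x|^2\le0\quad\text{on }\overline B_{1/2}\times\overline B_{1/2}.
\]
At a positive maximum we have $|x|<1/4$ and $0<t:=|x-y|<2/K$, so the point is interior. Put $e=(x-y)/t$, $Z=D^2v(x)$ and $P=D^2v(y)+32I-Z$. Varying $x$ alone gives $\tr Z\le CK/t$ and $Z_{ee}\le-cKt^{-3/4}$. Hence $F(Z)\ge cKt^{-1/2}I$ by Lemma \ref{alg}(i). Translating $x$ and $y$ together gives $P\ge0$. Varying $(x,y)$ in the direction $(e,-e)$ gives $P_{ee}\ge-4K\phi''(t)=\frac58Kt^{-3/4}$. By \eqref{quad},
\[
cKt^{-1/2}\tr P\le\sigma_2(Z+P)=\sigma_2(D^2v(y)+32I)\le C(K/t+\tr P)\le Ct^{-1/4}\tr P.
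\]
This is impossible for large $K$.
\end{proof}

We use the following theorem of Serre \cite{Se}: if $A$ is a compactly supported Lipschitz field of nonnegative symmetric matrices on $\R^n$, then
\[
\int(\det A)^{\frac1{n-1}}\,dx\le C(n)\Big(\int|\operatorname{div}A|\,dx\Big)^{\frac n{n-1}}.
\]

\begin{lemma}\label{sob}
Let $v$ be smooth and admissible on a closed ball, with $\sigma_2(D^2v)\ge1/4$. Let $m\ge1$, $d\mu=(1+\Delta v/m)\,dx$ and $n'=n/(n-1)$. For Lipschitz $\varphi\ge0$ vanishing on the boundary of the ball,
\begin{equation}\label{sob1}
\|\varphi\|_{L^{n'}(\mu)}\le C(n)\int|(I+F/m)D\varphi|\,dx.
\end{equation}
Moreover, for every Lipschitz $\varphi$,
\begin{equation}\label{sob2}
|D\varphi|\le|(I+F/m)D\varphi|\le C\min\big\{(1+\Delta v/m)|D\varphi|,\ (\Delta v)^{1/2}|\nabla_F\varphi|\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Serre's theorem to $A=\varphi(I+F/m)$. Its divergence is $(I+F/m)D\varphi$, and $\det(I+F/m)\ge(1+\Delta v/(4m))^{n-1}$ by Lemma \ref{alg}(i). Inequality \eqref{sob2} follows from $(4\Delta v)^{-1}I\le F\le2\Delta v\,I$.
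\end{proof}

\subsection{Weak Harnack Inequality}

\begin{proposition}\label{harnack}
Let $v$ be smooth and admissible in $B_4$, with $\sigma_2(D^2v)\ge1/4$ and $|Dv|\le M$, where $M\ge1$. Let $\psi>0$ be smooth with $L_v\psi\le0$, and let $\bar\psi$ be a median of $\psi$ on $B_3$ with respect to Lebesgue measure. Then
\[
\inf_{B_1}\psi\ge e^{-C(n)M}\,\bar\psi.
\]
If moreover $L_v\psi\le-1/2$, then $\bar\psi\ge c(n)/M$.
\end{proposition}

\begin{proof}
Take $m=M$ in Lemma \ref{sob}. The divergence theorem gives $\int_{B_4}\Delta v\le CM$, so $\mu(B_4)\le C$.

\emph{Step 1. Energy estimate.} The function $b=\log(\bar\psi/\psi)$ satisfies $L_vb=|\nabla_Fb|^2+|L_v\psi|/\psi$. Multiply by $\eta^2\chi(b)$, where $\eta$ is a cutoff in $B_4$ and $\chi\ge0$ is nondecreasing, and integrate by parts. The term containing $\chi'$ has a favorable sign. Letting $\chi\to\mathbf 1_{(k,\infty)}$ we get, for $-\infty\le k<\infty$,
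\[
\int_{\{b>k\}}\eta^2\Big(\frac12|\nabla_Fb|^2+\frac{|L_v\psi|}\psi\Big)\le4\int_{\{b>k\}}|D\eta|^2\Delta v.
\]
If $L_v\psi\le-1/2$, the case $k=-\infty$ gives $\int_{B_3}1/\psi\le CM$. This proves the last assertion. In general, the Cauchy--Schwarz inequality and \eqref{sob2} give
\begin{equation}\label{energy}
\int_{\{b>k\}}\eta\,|(I+F/M)Db|\,dx\le CM\|D\eta\|_\infty\,\mu\big(\{b>k\}\cap\operatorname{supp}\eta\big).
\end{equation}

\emph{Step 2. An $L^1(\mu)$ bound.} Put $\beta=b/M$. By \eqref{energy}, $\int_{B_3}|D\beta|\le C$. Since $0$ is a median of $\beta$, the Poincar\'e inequality gives $\int_{B_3}|\beta|\le C$. For a cutoff $\eta$ in $B_3$ with $\eta=1$ on $B_2$,
\[
\frac1M\int\eta\beta_+\Delta v=-\frac1M\int D(\eta\beta_+)\cdot Dv\le C.
\]
Hence $\int_{B_2}\beta_+\,d\mu\le C$.

\emph{Step 3. De Giorgi iteration.} For $K\ge1$ put $r_j=1+2^{-j}$, $k_j=K(1-2^{-j})$, and
\[
Y_j=\int_{B_{r_j}}(\beta-k_j)_+\,d\mu,\qquad \mu_j=\mu\big(\{\beta>k_{j+1}\}\cap B_{r_j}\big)\le\frac{2^{j+1}Y_j}K.
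\]
Let $\eta$ be a cutoff in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|D\eta|\le C2^j$. By \eqref{sob1}, \eqref{sob2} and \eqref{energy},
\[
\|\eta(\beta-k_{j+1})_+\|_{L^{n'}(\mu)}\le C2^j(\mu_j+Y_j).
\]
H\"older's inequality gives
\[
Y_{j+1}\le C2^j\mu_j^{1/n}(\mu_j+Y_j)\le C8^jK^{-1/n}Y_j^{1+1/n}.
\]
Since $Y_0\le C$, we have $Y_j\to0$ for $K=K(n)$ large. Thus $b\le KM$ in $B_1$.
\end{proof}

\subsection{Separation Estimate}
From here to the end of Section \ref{S5} we assume:
\begin{equation}\label{standing}
\begin{gathered}
u\in C^\infty(B_2)\text{ is admissible},\qquad 1\le f:=\sigma_2(D^2u)\le\Lambda,\\
M:=2+\osc_{B_2}u<\infty.
\end{gathered}
\end{equation}
We write $S=\Delta u$. By Lemma \ref{grad}, $|Du|\le CM$ in $B_{3/2}$.

By \cite{CNS}, the Dirichlet problem for $\sigma_2$ on a ball, with smooth positive right-hand side and smooth boundary values, has an admissible solution that is smooth up to the boundary. Let $W$ solve $\sigma_2(D^2W)=1/4$ in $B_1$ with $W=u$ on $\partial B_1$, and put $\psi=W-u$.

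\begin{proposition}\label{gap}
In $B_1$ we have $0<\psi\le CM(1-|x|)^{1/2}$ and $|DW|\le CM/(1-|x|)$. There is a universal $C_0\ge1$ such that
\[
\psi\ge\delta:=e^{-C_0M}\quad\text{in }B_{3/4}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{alg}(ii), $L_W\psi\le\frac12-\sqrt f\le-\frac12$, so $\psi>0$. For $|x_0|=1$, the function $u(x_0)+CM(1-x\cdot x_0)^{1/2}$ is concave and dominates $u$ on $\partial B_1$. It therefore dominates the subharmonic function $W$. Taking $x_0=x/|x|$ gives the upper bound for $\psi$. Lemma \ref{grad} gives the bound for $DW$. Finally, for $x_0\in B_{3/4}$, apply Proposition \ref{harnack} to $32^2W(x_0+x/32)$ and $32^2\psi(x_0+x/32)$.
\end{proof}

\section{Comparison Equation}\label{S3}

We call $G=G(x,\ell)\in C^\infty(\overline B_1\times\R)$ a \emph{profile} if it is independent of $\ell$ for large $\ell$, and
\[
f\le G\le3\Lambda,\qquad 0\le G_\ell\le\tfrac14,\qquad G_{\ell\ell}\ge-\tfrac14.
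\]
Given a profile, consider the problem
\begin{equation}\label{aux}
\sigma_2(D^2w)=G(x,\log\Delta w)\ \text{ in }B_1,\qquad w=u\ \text{ on }\partial B_1.
\end{equation}
For an admissible solution $w$ we always write
\[
s=\Delta w>1,\qquad g=\sigma_2(D^2w),\qquad Q=\frac sS+\frac Ss-2\ge\Big(\log\frac sS\Big)^2.
\]

\subsection{Solvability and Stability}

\begin{proposition}\label{solv}
Problem \eqref{aux} has an admissible solution $w\in C^\infty(\overline B_1)$, and the following hold.

\emph{(a)} $0\le u-w\le C(1-|x|^2)$, $\ \int_{B_1}(S+s)\le CM$, and $|Dw|\le CM/(1-|x|)$.

\emph{(b)} The matrix $a=s^{-1}F(D^2w)-s^{-2}G_\ell I$ satisfies $\frac34s^{-2}I\le a\le2I$ and $\tr a\ge\frac34$. With $G$ and its derivatives evaluated at $(x,\log s)$,
\[
a_{ij}s_{ij}\ge-|\Delta_xG|-|D_x(G-G_\ell)|^2.
\]

\emph{(c)} $\int_{B_1}Q\le\int_{B_1}(g-f)(1-S/s)_+$.
\end{proposition}

\begin{proof}
\emph{Step 1. Properties of a solution.} The first assertion in (a) follows by comparison with $u$ and $u+C(|x|^2-1)$. It gives $|Dw|\le CM$ on $\partial B_1$. The divergence theorem and Lemma \ref{grad} give the rest of (a).

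Put $\alpha(x,s)=G(x,\log s)/s$. Then
\[
\alpha_s=\frac{G_\ell-G}{s^2}<0,\qquad \alpha_{ss}=\frac{G_{\ell\ell}-3G_\ell+2G}{s^3}\ge\frac1{s^3}.
\]
The function $\sigma_2(A)/\tr A=\frac12(\tr A-|A|^2/\tr A)$ is concave on $\{\tr A>0\}$, and its derivative is nonnegative on $\Gamma_2$ by Lemma \ref{alg}(i). So \eqref{aux} is the concave elliptic equation
\[
\frac{\sigma_2(D^2w)}{\Delta w}-\alpha(x,\Delta w)=0,
\]
and $a$ is the coefficient matrix of its linearization. Since $F\ge s^{-1}I$, we have $\frac34F/s\le a\le F/s$. This gives the bounds for $a$. Differentiating twice and using concavity,
\[
a_{ij}s_{ij}\ge\Delta_x\alpha+2D_x\alpha_s\cdot Ds+\alpha_{ss}|Ds|^2\ge\Delta_x\alpha-\frac{|D_x\alpha_s|^2}{\alpha_{ss}}.
\]
This proves (b).

Let $z=w-u$, and let $\nu$ be the outer normal. On $\partial B_1$ we have $z=0$, so the tangential block of $D^2z$ is $z_\nu I$. Hence
\[
2\int_{B_1}\sigma_2(D^2z)=\int_{\partial B_1}F_{ij}(D^2z)z_i\nu_j=(n-1)\int_{\partial B_1}z_\nu^2\ge0.
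\]
On the other hand, by \eqref{quad} and Lemma \ref{alg}(ii),
\[
\sigma_2(D^2z)\le f+g-\frac sSf-\frac Ssg=-fQ+(g-f)\Big(1-\frac Ss\Big).
\]
Since $g\ge f\ge1$, this proves (c).

\emph{Step 2. Existence.} We use the continuity method along the profiles $f+t(G-f)$, $0\le t\le1$, starting from $w=u$. The linearized operator has no lower order terms, so the set of solvable $t$ is open. By the Evans--Krylov and Schauder theories \cite[Chapter 17]{GT}, it remains to bound $\|w\|_{C^2(\overline B_1)}$ uniformly in $t$. In this step only, constants may depend on higher norms of $u$ and $G$.

By (a), $z_\nu$ is bounded and nonnegative on $\partial B_1$. So the tangential block of $D^2w$ is bounded, and its trace is at least $F_{ij}(D^2u)\nu_i\nu_j>0$.

For a rotation field $R=x_i\partial_j-x_j\partial_i$ we have $a_{kl}(Rw)_{kl}=R_x\alpha$, which is bounded. Since $Rz=0$ on $\partial B_1$ and $\frac34\le\tr a\le2n$, the maximum principle gives $|Rz|\le C(1-|x|^2)$. This bounds the mixed second derivatives on $\partial B_1$. The equation is linear in $w_{\nu\nu}$, with the tangential trace as coefficient, so $w_{\nu\nu}$ is bounded too.

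Finally, by (b), $s+C|x|^2$ is a subsolution of $a_{ij}\partial_{ij}$. Hence $|D^2w|<s\le C$ in $B_1$.
\end{proof}

\subsection{Pogorelov Estimate}
The computation below is that of Chou--Wang \cite[Theorem 4.1]{CW}, with the constants recorded.

\begin{lemma}\label{pog}
There is a universal $C_1$ with the following property. Let $w$ solve \eqref{aux}. Let $N\ge M$, $\tau\ge1/N$, $t\ge N^{C_1}$, and $\rho=W-w-\tau$. Let $h$ be smooth with $|Dh|+|D^2h|\le N$, and suppose that $g=h$ on $\{\rho_+^6s>t\}$. Then $\rho_+^6s\le2nt$ in $B_1$.
\end{lemma}

\begin{proof}
By Propositions \ref{gap} and \ref{solv}(a), on $\{\rho>0\}$ we have $1-|x|\ge cN^{-4}$. Hence $\rho+|DW|+|Dw|\le R:=N^C$ there. Put $\kappa=1/(4R^2)$, and maximize $\rho_+^6e^{\kappa|Dw|^2/2}w_{\xi\xi}$ over $x\in B_1$ and $|\xi|=1$. If $\rho^6s\le t$ at the maximum point, we are done.

Otherwise $\sigma_2(D^2w)=h$ near that point. Rotate coordinates so that $D^2w$ is diagonal there, with $\xi=e_1$ and $\lambda_1\ge\dots\ge\lambda_n$. Note that $\lambda_1\ge s/n\ge1/n$. Put $b_i=w_{11i}/\lambda_1$. The first derivative test gives
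\begin{equation}\label{crit}
6\rho_i/\rho+\kappa w_i\lambda_i+b_i=0.
\end{equation}
Differentiating the equation gives $L_ww_k=h_k$ and $L_ww_{11}=h_{11}-2\sigma_2(D^2w_1)$. Applying Lemma \ref{alg}(iii) to the diagonal part of $D^2w_1$, we obtain
\[
L_ww_{11}\ge h_{11}-\frac{h_1^2}{2h}+2\sum_{i\ge2}w_{11i}^2.
\]
Also $L_w\rho\ge-2g\ge-6\Lambda$. The second derivative test now yields
\begin{equation}\label{second}
\frac C\rho+CN^2\ge\sum_iE_i+2\lambda_1\sum_{i\ge2}b_i^2,\qquad
E_i:=F_{ii}\Big(\kappa\lambda_i^2-\frac{6\rho_i^2}{\rho^2}-b_i^2\Big).
\end{equation}
We use \eqref{crit} and $\kappa^2w_i^2\le\kappa/4$ to eliminate either $b_i$ or $\rho_i$. This gives
\begin{equation}\label{Ei}
E_i\ge F_{ii}\Big(\frac\kappa2\lambda_i^2-\frac{78R^2}{\rho^2}\Big)\qquad\text{and}\qquad E_i\ge-\frac43F_{ii}b_i^2.
\end{equation}
Assume that $\rho\lambda_1\ge CR^2$ with $C$ large.

\emph{Case 1: $|\lambda_j|>\lambda_1/(2n)$ for some $j\ge2$.} Then $F_{jj}\lambda_j^2\ge c\lambda_1^3$, while $\sum_iF_{ii}\le n^2\lambda_1$. The first inequality in \eqref{Ei} gives $\sum_iE_i\ge c\kappa\lambda_1^3\ge c\kappa\lambda_1$.

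\emph{Case 2: $|\lambda_j|\le\lambda_1/(2n)$ for all $j\ge2$.} For $i\ge2$ we have $F_{ii}\le\frac32\lambda_1$, so $E_i+2\lambda_1b_i^2\ge0$. Since $F_{11}\ge1/s$, we also have $E_1\ge\frac\kappa4F_{11}\lambda_1^2\ge c\kappa\lambda_1$.

In both cases \eqref{second} gives $\rho\lambda_1\le N^C$. This bound also holds when $\rho\lambda_1<CR^2$. Thus $\rho^6s\le N^C$ at the maximum point, a contradiction if $C_1$ is large.
\end{proof}

\section{\texorpdfstring{$C^{1,\gamma}$ and $W^{2,p}$}{C1,gamma and W2,p} Estimates}\label{S4}

\begin{proposition}\label{decay}
There are universal constants $K\ge2$, $C_2$ and $C$ with the following property. Let $0<\theta\le\Lambda$ and $N\ge4/\delta$. Suppose that $h\in C^\infty(\overline B_1)$ satisfies $f\le h\le f+\theta$ and $|Dh|+|D^2h|\le N$. Define $p>0$ by $K^p=1+1/(C_2\theta)$. Then, for every integer $k\ge0$:

\emph{(a)} $\int_{B_{3/4}\cap\{S>N^CK^k\}}S\le N^CK^{-kp}$.

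\emph{(b)} There is a smooth $w_k$ such that $|D^2w_k|\le N^CK^k$ and $|u-w_k|\le N^CK^{-k(1+p/n)}$ in $B_{3/4}$.
\end{proposition}

\begin{proof}
Put
\[
\Psi_\tau=(\psi-\tau)_+^6,\qquad E(\tau,t)=\{x\in B_1:\Psi_\tau S>t\},\qquad I(\tau,t)=\int_{E(\tau,t)}\Psi_\tau S.
\]

\emph{Step 1. The comparison function.} Fix $\tau\ge\delta/4$ and $t\ge N^{C_1}$, and let $K_1=2\Lambda+2$. Choose a smooth positive $\Psi$ on $\overline B_1$ with $\Psi_\tau\le\Psi\le\Psi_\tau+1/\sup_{B_1}S$. Choose a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[L,\infty)$, and $\chi'+|\chi''|\le1/(4\Lambda)$, where $L$ is universal. Let $w$ solve \eqref{aux} with the profile
\[
G=f+(h-f)\,\chi\Big(\ell+\log\frac\Psi{2K_1t}\Big).
\]
Then $0\le g-f\le\theta\mathbf 1_{\mathcal A}$, where $\mathcal A=\{\Psi s>2K_1t\}$. Proposition \ref{solv}(c) gives $\int Q\le\theta|\mathcal A|$. On $\mathcal A\setminus E(\tau,t)$ we have $\Psi S\le2t$, so $s/S>K_1$ and $Q>2\Lambda$. This set therefore has measure at most $|\mathcal A|/2$, and we obtain
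\begin{equation}\label{meas}
|\mathcal A|\le2|E(\tau,t)|,\qquad\int_{B_1}Q\le2\theta|E(\tau,t)|.
\end{equation}

Let $v=(u+w)/2$. By \eqref{quad} and $\Psi\le CM^6$,
\begin{equation}\label{diff}
L_v(u-w)\ge-\Lambda\mathbf 1_{\mathcal A},\qquad s\ge\frac t{CM^6}\ \text{ on }\mathcal A.
\end{equation}
Since $L_v|x|^2\ge s$, the maximum principle gives $0\le u-w\le\varepsilon(t):=CM^6/t$.

Put $\tau'=\tau+\varepsilon(t)$ and $\rho=W-w-\tau'$. Then $\psi-\tau'\le\rho\le\psi-\tau$. Hence $g=h$ wherever $\rho_+^6s>2K_1e^Lt$. Lemma \ref{pog} gives
\begin{equation}\label{wbound}
\Psi_{\tau'}s\le K_2t,\qquad K_2:=4nK_1e^L.
\end{equation}

\emph{Step 2. Decay of the tails.} Let $C_2=8K_2$ and $K=C_2\Lambda$. Write $E,I$ for the quantities at $(\tau,t)$, and $E',I'$ for those at $(\tau',Kt)$. On $E'$, \eqref{wbound} gives $S/s>4$, so
\[
Q\ge\frac S{2s}\ge\frac{\Psi_{\tau'}S}{2K_2t}.
\]
By \eqref{meas}, $I'\le\frac12C_2\theta\,t|E|$. Since $E'\subset E$ and $\Psi_{\tau'}\le\Psi_\tau$,
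\[
t|E|=t|E\setminus E'|+t|E'|\le(I-I')+I'/K.
\]
As $C_2\theta\le K$, it follows that $I'\le C_2\theta(I-I')$, that is, $I'\le K^{-p}I$.

Now put $t_k=K^kt_0$, $\tau_0=\delta/4$ and $\tau_{k+1}=\tau_k+\varepsilon(t_k)$. Here $t_0=N^C\ge N^{C_1}$ is so large that $\tau_k\le\delta/2$ for all $k$. Then
\begin{equation}\label{Ik}
I(\tau_k,t_k)\le CM^7K^{-kp}.
\end{equation}
By Proposition \ref{gap}, $\Psi_{\tau_k}\ge N^{-6}$ in $B_{3/4}$, and (a) follows.

\emph{Step 3. Uniform approximation.} Let $w_k$ be the function $w$ of Step 1 for $(\tau_k,t_k)$. Its Hessian bound follows from \eqref{wbound}. By \eqref{meas} and \eqref{Ik}, $|\mathcal A|\le N^CK^{-k(1+p)}$. Together with \eqref{diff} this gives
\[
J:=\Big(\int_{\mathcal A}(1+\Delta v)^{1-n}\,dx\Big)^{1/n}\le N^CK^{-k(1+p/n)}.
\]
We use Lemma \ref{sob} for $v$ with $m=1$. Note that $\sigma_2(D^2v)\ge1$ and $\mu(B_1)\le CM$. For $l\ge0$ let $\varphi=(u-w_k-l)_+$ and $V(l)=\mu(\{\varphi>0\})$. Testing \eqref{diff} with $\varphi$ and using H\"older's inequality, we obtain
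\[
\|\varphi\|_{L^{n'}(\mu)}^2\le CV(l)\int|\nabla_F\varphi|^2\,dx\le CV(l)\int_{\mathcal A}\varphi\,dx\le CV(l)J\,\|\varphi\|_{L^{n'}(\mu)}.
\]
Hence $V(l')\le\big(CJV(l)/(l'-l)\big)^{n'}$ for $l'>l\ge0$. Since $n'>1$, iteration along the levels $l_\infty(1-2^{-j})$ gives $V(l_\infty)=0$ for $l_\infty=CJ\mu(B_1)^{1/n}$. This proves (b).
\end{proof}

\begin{corollary}\label{reg}
\emph{(i)} There is a universal $\gamma\in(0,1)$ such that $[Du]_{C^\gamma(B_{1/2})}\le e^{CM}$.

\emph{(ii)} For each $q\ge1$ there are $\theta_q,C_q>0$, depending only on $n,\Lambda,q$, with the following property. If $0<r\le1/2$ and $|f(x)-f(y)|\le\theta_q$ whenever $|x-y|\le r$, then
\[
|\{S>t\}\cap B_{3/4}|\le(e^M/r)^{C_q}\,t^{-q}\quad\text{for all }t>0.
\]
\end{corollary}

\begin{proof}
For (i), take $h\equiv\Lambda$, $\theta=\Lambda$ and $N=4/\delta$, so that $p$ is universal. Let $x\in B_{5/8}$ and $r<1/8$. By Proposition \ref{decay}(b), on $B_r(x)$ the function $u$ differs from the tangent plane of $w_k$ at $x$ by at most $N^C(K^{-k(1+p/n)}+K^kr^2)$. Choose $k$ with $K^k$ comparable to $r^{-2n/(2n+p)}$. The error is then at most $N^Cr^{1+\gamma}$, where $\gamma=p/(2n+p)$. Campanato's characterization of $C^{1,\gamma}$ gives (i).

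For (ii), choose $\theta\le\Lambda$ so small that $p\ge q$, and put $\theta_q=\theta/2$. Let $f_r$ be the mollification of $f$ at scale $r$. Apply Proposition \ref{decay}(a) with $h=f_r+\theta/2$ and $N=4/\delta+Cr^{-2}$.
\end{proof}

\section{Iteration on the Levels of the Laplacian}\label{S5}

Write $\langle y\rangle=\min\{1,y_+\}$. For a positive function $T$ and a set $U\subset B_1$ put
\[
X(T,U)=\int_U\big\langle\log(S/T)\big\rangle^2\,dx.
\]
This quantity decreases when $T$ increases, and it is at most $|\{S>T\}\cap U|$.

\begin{lemma}\label{step}
There is a universal $C_3\ge1$ with the following property. Let $N\ge4/\delta$ and $1/N\le\varepsilon\le1/64$. Let $h,T\in C^\infty(\overline B_1)$ satisfy
\[
|h-f|\le\varepsilon,\quad|Dh|+|D^2h|\le N,\quad1\le T\le N,\quad|D\log T|+|D^2\log T|\le N^2.
\]
If $X:=X(T,B_1)\le N^{-C_3}$, then $X(e^{65\varepsilon}T,B_{1/2})\le X/16$.
\end{lemma}

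\begin{proof}
\emph{Step 1. The profile.} Let $\xi$ be smooth and odd, with $\xi(y)=y$ for $|y|\le1/2$, $\xi$ constant on $[1,\infty)$, $0\le\xi'\le1$ and $|\xi''|\le4$. Let $\Theta$ be smooth and convex, with $\Theta(y)=0$ for $y\le-\varepsilon$ and $\Theta(y)=y$ for $y\ge\varepsilon$. Put
\[
\widehat G=h+\tfrac1{16}\,\xi(\ell-\log T-32\varepsilon),\qquad G=f+\Theta(\widehat G-f).
\]
Since $0\le\Theta'\le1$ and $\Theta''\ge0$, $G$ is a profile. Let $w$ solve \eqref{aux}, and put $y=\log(s/T)$. From $\Theta(\cdot)\le(\cdot+\varepsilon)_+$ we get
\begin{equation}\label{gf}
0\le g-f\le\tfrac1{16}\big(32\varepsilon+\xi(y-32\varepsilon)\big)_+\le\tfrac18\langle y\rangle.
\end{equation}
On the open set $\{\ell-\log T>64\varepsilon\}$ we have $\widehat G-f\ge\varepsilon$, and so $G=\widehat G$ there.

\emph{Step 2. Integral estimate.} Let $d=|\log(s/S)|$. Then $d^2\le Q$, $(1-S/s)_+\le d$, and $\langle y\rangle\le\langle\log(S/T)\rangle+d$. Proposition \ref{solv}(c) and \eqref{gf} give
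\[
\|d\|_2^2\le\tfrac18\big(X^{1/2}+\|d\|_2\big)\|d\|_2.
\]
Therefore
\begin{equation}\label{dL2}
\int_{B_1}d^2\le\frac X{49},\qquad|\{y>64\varepsilon\}|\le\frac1{(64\varepsilon)^2}\int_{B_1}\langle y\rangle^2\le N^2X.
\end{equation}

\emph{Step 3. Pointwise estimate for $s$.} Where $s>e^2N$ we have $y>2$, so $g=h+\xi(1)/16$. Also $W-w\le CM$. Lemma \ref{pog} with $\tau=\delta/2$, together with Proposition \ref{gap}, gives $s\le N^C$ in $B_{3/4}$.

Choose a smooth $\zeta\ge0$ with $\zeta=0$ in $B_{1/2}$, $\zeta\ge s$ on $\partial B_{3/4}$, and $|D^2\zeta|\le N^C$. Put $z=s-e^{64\varepsilon}T-\zeta$. The set $\{z>0\}$ lies in $\{y>64\varepsilon\}$, where $G=\widehat G$, so no derivative of $f$ enters the equation there. By Proposition \ref{solv}(b),
\[
a_{ij}z_{ij}\ge-N^C\quad\text{and}\quad a\ge N^{-C}I\qquad\text{on }\{z>0\}\cap B_{3/4}.
\]
The Alexandrov maximum principle \cite[Theorem 9.1]{GT} and \eqref{dL2} give
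\[
\sup_{B_{3/4}}z\le N^C(N^2X)^{1/n}\le1/N\le\varepsilon,
\]
provided $C_3$ is large. Since $T\ge1$, we get $s\le e^{65\varepsilon}T$ in $B_{1/2}$. Thus $\log\big(S/(e^{65\varepsilon}T)\big)\le d$ in $B_{1/2}$, and the lemma follows from \eqref{dL2}.
\end{proof}

\begin{proposition}\label{dini}
Assume \eqref{standing}, and let $|f(x)-f(y)|\le\omega(|x-y|)$ in $B_2$ with $\omega$ nondecreasing. Put $H=M+\int_0^1\omega(r)\,dr/r$. Then $\Delta u\le e^{CH}$ in $B_{1/4}$.
\end{proposition}

\begin{proof}
We may assume $H<\infty$. Monotonicity gives $\omega(r)\le H/\log(1/r)$ for $r<1$. Apply Corollary \ref{reg}(ii), with $q=C_3+1$ and $r=e^{-CH}$, to the functions $16u(x_0+x/4)$, $x_0\in\overline B_1$. A finite covering gives
\begin{equation}\label{tail}
|\{S>t\}\cap B_1|\le e^{CH}t^{-C_3-1}\quad\text{for all }t>0.
\end{equation}

Let $N_0=e^{C_4H}$, with $C_4$ universal and large. Fix $\eta\in C_c^\infty(B_{1/2})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/4}$. Define
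\begin{gather*}
N_k=2^{k/C_3}N_0,\qquad r_k=N_k^{-1/3},\qquad\varepsilon_k=\omega(r_k)+1/N_k,\\
t_0=N_0,\qquad t_{k+1}=e^{65\varepsilon_k}t_k,\qquad T_k=\Big(\frac\eta{t_k}+\frac1{N_k}\Big)^{-1}.
\end{gather*}
Let $h_k$ be the mollification of $f$ at scale $r_k$. Then $\varepsilon_k\le3/C_4+1/N_0$, $|h_k-f|\le\varepsilon_k$, and $|Dh_k|+|D^2h_k|\le CN_k^{2/3}$. Moreover
\[
N_0/2\le T_k\le N_k,\qquad|D\log T_k|+|D^2\log T_k|\le C(N_k/N_0)^2.
\]
For large $C_4$, the data $(N_k,\varepsilon_k,h_k,T_k)$ therefore satisfy the pointwise hypotheses of Lemma \ref{step}, and $e^{65\varepsilon_k}\le2^{1/C_3}$. The last inequality implies $T_{k+1}\ge e^{65\varepsilon_k}T_k$.

We claim that $X_k:=X(T_k,B_1)\le N_k^{-C_3}$ for all $k$. For $k=0$ this follows from \eqref{tail} with $t=N_0/2$. Suppose it holds for $k$. Since $T_{k+1}=N_{k+1}$ outside $B_{1/2}$, Lemma \ref{step} and \eqref{tail} give
\[
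X_{k+1}\le\frac{X_k}{16}+|\{S>N_{k+1}\}\cap B_1|\le\Big(\frac18+\frac{e^{CH}}{N_0}\Big)N_{k+1}^{-C_3}\le N_{k+1}^{-C_3}.
\]
This proves the claim.

The radii $r_k$ decrease geometrically with a universal ratio, so $\sum_k\varepsilon_k\le CH$. Hence $t_\infty:=\lim t_k\le e^{CH}$. In $B_{1/4}$ we have $T_k\le t_\infty$, and therefore $X(t_\infty,B_{1/4})\le X_k\to0$. Thus $S\le t_\infty$ in $B_{1/4}$.
\end{proof}

\section{Proof of Main Theorems}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M=2+\osc_{B_1}u$, which we may assume finite, and fix $x_0\in B_{1/2}$. For $R\le1/4$ the function
\[
u_R(x)=\Lambda^{1/2}R^{-2}u(x_0+Rx)
\]
satisfies \eqref{standing} with $\Lambda^2$ in place of $\Lambda$. Apply Lemma \ref{grad} and Corollary \ref{reg}(i) to $u_{1/4}$. They show that $x\mapsto(x,u(x),Du(x))$ has $C^\gamma$ seminorm at most $e^{CM}$ on $B_{1/8}(x_0)$. Consequently $\sigma_2(D^2u_{1/16})$ has in $B_2$ the modulus of continuity
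\[
\widetilde\omega(r)=\Lambda\min\big\{\Lambda,\ \omega(e^{CM}r^\gamma)\big\}.
\]
A change of variables gives
\[
\int_0^1\frac{\widetilde\omega(r)}r\,dr\le\frac\Lambda\gamma\Big(\int_0^1\frac{\omega(r)}r\,dr+C\Lambda M\Big).
\]
Proposition \ref{dini}, applied to $u_{1/16}$, now gives \eqref{est}, because $|D^2u|<\Delta u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $U$ is a convex function of two variables, then $u(x)=U(x_1,x_2)$ has $\sigma_2(D^2u)=\det D^2U$. So it suffices to treat $n=2$.

\emph{Part} (i). The sharpness of the planar estimate is known \cite{WY2}; here is an explicit example. For $\varepsilon=e^{4-M}$ put
\[
U(x,y)=x\operatorname{arcsinh}\frac x{\varepsilon\cos y}-\sqrt{x^2+\varepsilon^2\cos^2y}.
\]
With $p=U_x$ we have $x=\varepsilon\sinh p\cos y$ and $U_y=\varepsilon\cosh p\sin y$. Hence
\[
U_{xx}=\frac1{\varepsilon\cosh p\cos y},\qquad U_{xy}=\tanh p\tan y,\qquad U_{yy}=\frac{1+U_{xy}^2}{U_{xx}},
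\]
so $\det D^2U=1$. In $B_1$ we have $-2\le U\le\log(5/\varepsilon)$. Thus $\osc U\le M$, while $U_{xx}(0)=e^{M-4}$.

\emph{Part} (ii). The construction is in the spirit of Wang's examples \cite{Wa}. By concavity, $\omega$ is nondecreasing and $\omega(r)/r$ is nonincreasing. Choose $L$ with $\int_{-L}^0\omega(e^\sigma)\,d\sigma\ge\mathcal D$. Let $\phi$ be the mollification of $\omega(e^\sigma)\mathbf 1_{[-L,0]}(\sigma)$ at scale $1$. Then $\phi+|\phi'|+|\phi''|\le C\omega(e^\sigma)$.

For a small absolute constant $\kappa$, put $A(\sigma)=\kappa\int_\sigma^\infty\phi$. Define $U(0)=0$, and elsewhere define $U>0$ by
\begin{equation}\label{impl}
e^{A(\log U)}x^2+e^{-A(\log U)}y^2=2U.
\end{equation}
Since $|A'|\le1/2$, this determines $U$ uniquely, and $U$ is smooth away from $0$. Near $0$ it is a quadratic polynomial with $\det D^2U=1$ and $U_{xx}(0)=e^{A(-\infty)}\ge e^{\kappa\mathcal D}$. Since $A=0$ on $[1,\infty)$, we have $0\le U\le e$ in $B_1$.

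For $0<t\le e$, the function
\[
t^{-1}U\big(\sqrt t\,e^{-A(\log t)/2}x,\ \sqrt t\,e^{A(\log t)/2}y\big)
\]
satisfies \eqref{impl} with $A$ replaced by $A(\cdot+\log t)-A(\log t)$. The latter has norm at most $C\kappa\omega(t)$ in $C^3([-1,1])$. By implicit differentiation, along its level set $\{x^2+y^2=2\}$ the rescaled function differs from $(x^2+y^2)/2$ by at most $C\kappa\omega(t)$ in all derivatives up to order three.

The rescaling preserves the Hessian determinant, and $e^{A(\log t)}\le C/t$. Hence, with $f=\det D^2U$, on $\{U=t\}$ we have $D^2U>0$ and
\[
|f-1|\le C\kappa\omega(t),\qquad|Df|\le C\kappa\omega(t)/t,\qquad|DU|\le C.
\]
Take two points of $B_1$ at distance $r$. If $U\ge r$ on the segment joining them, the bound for $Df$ shows that the values of $f$ differ by at most $C\kappa\omega(r)$. Otherwise $U\le Cr$ at both points, and the bound for $f-1$ gives the same conclusion. It remains to choose $\kappa$ with $C\kappa\le1/2$.
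\end{proof}

\begin{proof}[Proof of Corollary \ref{visc}]
Fix $R<1$. By \cite{CNS}, solve $\sigma_2(D^2u_j)=f_j$ in $B_R$, where $f_j$ are mollifications of $f$ and the smooth boundary values converge uniformly to $u$. For each small $\varepsilon>0$ and all large $j$, the functions $(1+\varepsilon)u_j$ and $(1-\varepsilon)u_j$ are a strict classical subsolution and supersolution, respectively. Comparing them with $u$ shows that $u_j\to u$ uniformly. The $f_j$ have the same bounds and modulus as $f$. Apply Theorem \ref{main} to $u_j$, rescaled to balls contained in $B_R$, and let $j\to\infty$ and then $R\to1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM} E. Bombieri, E. De Giorgi, M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. \textbf{32} (1969), 255--267.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

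\bibitem{CZZ} R. Chen, X. Zhou, R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation}, arXiv:2608.29484.

\bibitem{CW} K.-S. Chou, X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{Fan} Z. Fan, \emph{Hessian estimates for the sigma-2 equation with variable right-hand side terms in dimension 4}, arXiv preprint, September 2025.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{He} R. He, \emph{Gradient estimates for Hessian equations with measure data}, arXiv:2610.38846.

\bibitem{Hz} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. \textbf{7} (1959), 1--52.

\bibitem{HLT} J.-Y. Hung, J. Liu, N. S. Trudinger, \emph{A new approach to interior estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

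\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{LW} Z. Li, K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

\bibitem{Ly1} Y. Lyu, \emph{Interior $W^{2,p}$ regularity for the sigma-2 equation}, arXiv:2609.08297.

\bibitem{Ly2} Y. Lyu, \emph{$C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ regularity for the 2-Hessian equation}, arXiv:2610.35839.

\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. \textbf{14} (1961), 577--591.

\bibitem{Qiu} G. Qiu, \emph{Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. \textbf{19} (2024), 577--598.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

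\bibitem{SY} R. Shankar, Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. \textbf{201} (2025), 489--513.

\bibitem{Tr} N. S. Trudinger, \emph{Weak solutions of Hessian equations}, Comm. Partial Differential Equations \textbf{22} (1997), 1251--1261.

\bibitem{Ur} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. \textbf{39} (1990), 355--382.

\bibitem{WaY} D. Wang, Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. \textbf{136} (2014), 481--499.

\bibitem{Wa} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. \textbf{123} (1995), 841--845.

\bibitem{WY2} M. Warren, Y. Yuan, \emph{Explicit gradient estimates for minimal Lagrangian surfaces of dimension two}, Math. Z. \textbf{262} (2009), 867--879.

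\bibitem{WY3} M. Warren, Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

\end{thebibliography}
\end{document}
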